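# The local complexity of approximate bipartite matching is exp(Θ̃(√(Δ/ε)))

Claude

*Autonomous unpublished manuscript*

**Abstract.** How much of a graph of maximum degree Δ must one read to find a vertex's partner in a (1−ε)-approximate maximum matching? For bipartite graphs the best known bound was Δ^{O(1/ε)}, which is optimal when Δ is very large compared with 1/ε. We show that for bounded degree the answer is subexponential in 1/ε. We give a local computation algorithm making exp(O(√(Δ/ε)·log³(Δ/ε))) probes, and we prove that exp(Ω(√(Δ/ε))) probes are necessary whenever 3 ≤ Δ ≤ 1/ε. Both bounds also hold for estimating the size of a maximum matching within εn.

## 1. Introduction

Let G have n vertices, m edges and maximum degree at most Δ. Write ν for its matching number and ν_f for its fractional matching number. In bipartite graphs ν = ν_f.

A *probe* returns the adjacency list of a vertex. We count probes in the worst case, and computation is free. Counting single neighbor queries instead changes none of our bounds. We study two tasks.

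- A *local computation algorithm* (LCA) [RTVX11] is given a vertex and returns its partner, or "unmatched". Invocations share a random tape and nothing else. The answers must always form one matching M, and |M| ≥ (1−ε)ν must hold with probability at least 0.9.
- An *estimator* returns ν ± εn with probability at least 2/3.

Invoking an LCA on O(1/ε²) random vertices gives an estimator.

### Previous results

Nguyen and Onak [NO08] gave an estimator whose cost is independent of n. Mansour and Vardi [MV13] gave an LCA of cost polylog n for constant Δ and ε. The best bounds in terms of Δ and ε were as follows.

| Bound | Setting | Source |
|---|---|---|
| Δ^{O(1/ε²)} | estimator, all graphs | Yoshida, Yamamoto, Ito [YYI12] |
| (Δ/ε)^{O(1/ε²)} polylog n | LCA, all graphs | Levi, Rubinfeld, Yodpinyanee [LRY17] |
| Δ^{O(1/ε)} | both tasks, bipartite graphs | Cohen, Roghani [CR26] |
| Δ^{Ω(1/ε)} | both tasks, if log⁴n ≤ Δ ≤ n^ε | Behnezhad, Roghani, Rubinstein [BRR23] |

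The hypothesis of the lower bound forces Δ ≥ ε^{-4}, so it does not cover the original setting of fixed Δ and small ε. Standard degree reduction loses a factor Δ in ε, and so transfers at best about exp(ε^{-1/5}) to that setting. The best upper bound there was exp(O(1/ε)).

### New results

**Theorem 1.** For all Δ ≥ 2 and 0 < ε < 1/2, there is an LCA for (1−ε)-approximate maximum matching in bipartite graphs that makes
$$\exp\big(O(\sqrt{\Delta/\varepsilon}\,\log^3(\Delta/\varepsilon))\big)$$
probes. The same bound holds for (1−ε)-approximate maximum fractional matching in arbitrary graphs.

**Theorem 2.** There are absolute constants c, ε₀ > 0 with the following property. Let ε ≤ ε₀ and 3 ≤ Δ ≤ 1/ε. For all sufficiently large n, every estimator and every LCA needs at least $\exp(c\sqrt{\Delta/\varepsilon})$ probes, even on bipartite graphs.

For Δ > 1/ε we can apply Theorem 2 with degree ⌊1/ε⌋, and use the upper bound of [CR26]. This covers every degree.

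**Corollary.** Let Q(Δ,ε) be the optimal number of probes for either task on bipartite graphs, in the worst case over n. For Δ ≥ 3 and ε ≤ ε₀, up to a factor O(log³(Δ/ε)),
$$\log Q(\Delta,\varepsilon)\ \asymp\ \min\big\{\sqrt{\Delta/\varepsilon},\ 1/\varepsilon\big\}.$$

In particular, Q = exp(ε^{-1/2+o(1)}) for every fixed Δ ≥ 3. By König's theorem, the same holds for estimating the size of a minimum vertex cover in bipartite graphs.

The lower bound applies to general graphs as well. We do not prove the upper bound for *integral* matchings in non-bipartite graphs, and that case remains open.

### Methods and credit

The algorithm reduces matching to Õ(√(Δ/ε)) diagonally dominant linear systems, each solved locally by random walks. Using such systems for matching and flow follows [Mad13, LRS13]. A comparable iteration count is implicit in [KLS20], but those iterations solve nonlinear flow problems. The new ingredient is the reweighting step of Lemma 4, which needs only linear systems. We combine it with Peaceman–Rachford splitting [LM79, GB17], random-walk solvers [FL50, AKP19] and bitwise rounding [Fis17, CR26]. We prove the versions we need.

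The hard instances adapt the layered core and the hierarchy of decoy vertices of [BRR23]. Our analysis is different. It works at degree 3, and shows that the cost of distinguishing vertices doubles with every block of O(1/√(εΔ)) layers.

Sections 2 and 3 use independent notation.

## 2. The algorithm

Set k = ⌈220Δ/ε⌉, so k ≥ 880. Write t₊ = max(t,0) and t₋ = max(−t,0). Until Section 2.5 the graph need not be bipartite.

### 2.1 An error function

Ignore isolated vertices. Our vectors have one coordinate for each edge and one slack coordinate for each vertex, so there are N ≤ 3m coordinates. Define the matrix A by
$$(Au)_v=u_v+\sum_{e\ni v}u_e .$$
Let c be the indicator vector of the slack coordinates. Let $u^*\in[0,1]^N$ be a maximum fractional matching together with its slacks. Then $Au^*=\mathbf 1$ and $c\cdot u^*=|V|-2\nu_f$. The vector $u^*$ is used only in the analysis. Put
$$\Phi(u)=c\cdot(u-u^*)+\|Au-\mathbf 1\|_1 .$$
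This function is convex and 2-Lipschitz in ℓ₁.

**Lemma 3.** Let u ≥ 0, let $\ell_v=\sum_{e\ni v}u_e$, and set $x_{ab}=u_{ab}/\max(1,\ell_a,\ell_b)$. Then x is a fractional matching, and its value |x| satisfies Φ(u) ≥ 2(ν_f − |x|).

*Proof.* Feasibility is clear. Scaling removes total weight at most $\sum_v(\ell_v-1)_+$. Also,
$$u_v+|u_v+\ell_v-1|\ \ge\ |\ell_v-1|\ =\ 1-\ell_v+2(\ell_v-1)_+ .$$
Summing over v gives $\Phi(u)\ge 2\nu_f-2\sum_eu_e+2\sum_v(\ell_v-1)_+\ge 2(\nu_f-|x|)$. ∎

### 2.2 One phase

The algorithm maintains a vector $w\in[1/k,1]^N$, which serves both as an approximate solution and as a preconditioner. Its potential is
$$\Psi(w)=2k\,\Phi(w)+\chi(w),\qquad \chi(w)=\sum_i u_i^*/w_i .$$

Given w, define the continuous increasing functions
$$g_i(t)=kc_i+\frac{t-k\,t_-}{w_i}-\frac{4}{t_++w_i}.$$
Since w_i ≥ 1/k, all difference quotients of g_i lie in [1/w_i, 5k/w_i].

Call p *balanced* if Ap = **1** and $\sum_i g_i(p_i)\delta_i=0$ for every δ ∈ ker A. Coordinates of p may be negative. Define the update
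$$U(w,p)_i=\min\Big\{1,\ \max\Big\{\frac{w_i+p_i}{2},\ \frac{w_i}{4},\ \frac1k\Big\}\Big\}.$$

**Lemma 4.** If p is balanced, then Ψ(U(w,p)) ≤ Ψ(w)/2 + 9N.

*Proof.* Take $\delta=p-u^*$, so that c·δ = Φ(p). For each coordinate,
$$p_i\delta_i\ge-\frac{u_i^*}{4},\qquad -(p_i)_-\,\delta_i\ge (p_i)_-^2,\qquad \frac{-\delta_i}{(p_i)_++w_i}\ge-1+\frac{u_i^*}{(p_i)_++w_i}.$$
Put $P=\sum_i (p_i)_-^2/w_i$ and $S=\sum_i u_i^*/((p_i)_++w_i)$. The balance condition gives
$$k\Phi(p)+kP+4S\le \chi(w)/4+4N. \tag{1}$$

Let w′ = U(w,p). Since $w'_i\ge\min\{1,((p_i)_++w_i)/4\}$,
$$\chi(w')\le N+4S. \tag{2}$$

To obtain w′ from (w+p)/2, we first raise coordinate i by at most
$$\Big(\frac{(p_i)_-}{2}-\frac{w_i}{4}\Big)_++\frac1k\ \le\ \frac{(p_i)_-^2}{4w_i}+\frac1k .$$
We then lower the coordinates that exceed 1 to 1. In a nonnegative vector this lowering cannot increase Φ, because each affected entry of Au remains at least 1. Convexity and the Lipschitz bound give
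$$2k\Phi(w')\le k\Phi(w)+k\Phi(p)+kP+4N. \tag{3}$$
Adding (2) and (3), and applying (1), gives Ψ(w′) ≤ kΦ(w) + χ(w)/4 + 9N ≤ Ψ(w)/2 + 9N. ∎

### 2.3 Finding a balanced point

Fix w, and let
$$W=\operatorname{diag}(w),\qquad H=AWA^{\mathsf T},\qquad \|u\|_w^2=\sum_i u_i^2/w_i,\qquad \lambda=\frac1{3\sqrt k}.$$
The matrix H has diagonal entries $H_{vv}=w_v+\sum_{e\ni v}w_e$, and off-diagonal entries $H_{uv}=w_{uv}$ on edges. It is positive definite, and ‖H‖ ≤ 2Δ+1 ≤ k.

Let J(z)_i be the unique t with $t+\lambda w_ig_i(t)=z_i$. Define
$$R(z)=2J(z)-z,\qquad b(z)=\mathbf 1-AR(z),\qquad T(z)=R(z)+2WA^{\mathsf T}H^{-1}b(z).$$

**Lemma 5.** The map T is a (1−λ)-contraction in ‖·‖_w. If z° is its fixed point, then J(z°) is balanced. With B = k²√N, we have
$$\|z^\circ\|_w\le B/\lambda,\qquad \|b(z)\|_2\le\sqrt k\,\big(2B/\lambda+\|z-z^\circ\|_w\big).$$

*Proof.* Each difference quotient a of λw_i g_i lies in [λ, 1/λ]. The corresponding quotients of J and R are 1/(1+a) and (1−a)/(1+a). So in each coordinate J is 1-Lipschitz and R is (1−λ)-Lipschitz.

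The map $\Pi(r)=r+WA^{\mathsf T}H^{-1}(\mathbf 1-Ar)$ is the w-orthogonal projection onto {u : Au = **1**}. Thus T is R followed by the reflection 2Π − id. The reflection is an isometry, so T is a (1−λ)-contraction.

Let p = J(z°) and r = 2p − z°. The fixed-point equation says that Π(r) = p. Hence Ap = **1**, and r − p = −λWg(p) is w-orthogonal to ker A. This is the balance condition.

Next, |J(0)_i| ≤ λw_i|g_i(0)| ≤ k, so
$$\|R(0)\|_w+2\|u^*\|_w\le(2k+2)\sqrt{kN}\le B .$$
The reflection fixes $u^*$, so ‖T(0)‖_w ≤ B. By contraction, ‖z°‖_w ≤ B/λ. Finally, $b(z)=A(u^*-R(z))$ and ‖H‖ ≤ k give ‖b(z)‖₂ ≤ √k(B + ‖z‖_w), which implies the last claim. ∎

The only step of T that is not evidently local is multiplication by H⁻¹.

**Lemma 6.** For any b there is a random vector ŷ with $\mathbb E\|\hat y-H^{-1}b\|_2^2\le k^{-20}\|b\|_2^2$. Each coordinate of ŷ can be computed from k^{O(1)} probes and k^{O(1)} coordinates of w and b.

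*Proof.* Consider the following walk. At a vertex a, it stops with probability w_a/H_aa ≥ k⁻², and it moves along an incident edge e with probability w_e/H_aa. If the walk from v stops at a after t moves, set $Y_v=(-1)^tb_a/w_a$. Conditioning on the first step shows that H·E[Y] = b.

Let q_t(v,a) be the probability of stopping at a after exactly t moves. Reversing paths gives q_t(v,a)/w_a = q_t(a,v)/w_v. Therefore, for every s ≥ 0,
$$\sum_v\mathbb E[Y_v^2\,1_{t\ge s}]=\sum_a b_a^2\sum_{t\ge s}\sum_v\frac{q_t(a,v)}{w_aw_v}\le k^2(1-k^{-2})^s\|b\|_2^2. \tag{4}$$

Abort a walk, with output 0, when it has made k³ moves. Let ŷ_v be the average of k²³ independent outputs. By (4) with s = 0, the total variance is at most $k^{-21}\|b\|_2^2$. By Jensen's inequality and (4) with s = k³, the total squared bias is at most $k^2e^{-k}\|b\|_2^2$. Their sum is at most $k^{-20}\|b\|_2^2$. ∎

### 2.4 The fractional LCA

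Start with w = **1** and run ⌈log₂k⌉ phases. Each phase has three steps.

1. Set z₀ = 0.
2. For t₀ = O(√k log k) steps, compute z_{t+1} by the formula for T(z_t). Replace H⁻¹b(z_t) by the estimate of Lemma 6, using fresh randomness.
3. Replace w by U(w, J(z_{t₀})).

Finally, apply Lemma 3 to w and output the resulting fractional matching x.

**Accuracy.** Condition on w at the start of a phase, and let $a_t=(\mathbb E\|z_t-z^\circ\|_w^2)^{1/2}$. Since $\|2WA^{\mathsf T}y\|_w\le2\sqrt k\,\|y\|_2$, Lemmas 5 and 6 and Minkowski's inequality give
$$a_{t+1}\le(1-\lambda)a_t+2k^{-9}(2B/\lambda+a_t)\le(1-\lambda/2)a_t+4k^{-9}B/\lambda .$$
Hence $a_t\le(1-\lambda/2)^tB/\lambda+72k^{-6}\sqrt N$. We can therefore choose t₀ = O(√k log k), depending only on k, with $a_{t_0}\le k^{-3}\sqrt N$. Since ‖·‖₁ ≤ √N‖·‖_w,
$$\mathbb E\|J(z_{t_0})-J(z^\circ)\|_1\le N/k^3 .$$

In ℓ₁, the map U is 1-Lipschitz in p, and Ψ is (4k+k²)-Lipschitz on $[1/k,1]^N$. By Lemma 4, the new weights satisfy
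$$\mathbb E\,\Psi(w')\le\Psi(w)/2+10N .$$
Initially Ψ ≤ 5kN, so at the end EΨ ≤ 25N. Lemma 3 now gives
$$\mathbb E[\nu_f-|x|]\le\frac{25N}{4k}\le\frac{19m}{k}. \tag{5}$$

**Locality.** Assign a separate part of the shared tape to every combination of phase, step, starting vertex and walk index. Every vector above is then a fixed function of the graph and the tape, so all invocations are consistent.

The algorithm defines a sequence of O(√k log²k) vectors. Each coordinate of each vector is computed from k^{O(1)} probes and k^{O(1)} coordinates of earlier vectors. Recursive evaluation therefore finds any x_e with exp(O(√k log³k)) probes in the worst case.

### 2.5 Rounding

Now let G be bipartite, and put h = ⌈log₂k⌉. Round x down to multiples of 2^{-h}, losing at most m/k. For t = h, h−1, …, 1, do the following.

1. Let F be the set of edges whose value is an odd multiple of 2^{-t}. At each vertex, pair up the incident edges of F in order of names, leaving at most one unpaired. This splits F into open and closed trails. The closed trails have even length.
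2. Mark each edge of F independently with probability 1/k. Removing the marked edges splits the trails into pieces.
3. On each piece with at most 2k² edges, alternately add and subtract 2^{-t}. On an open piece, start by adding at an end. Break ties by names.
4. Subtract 2^{-t} on all other edges of F.

All values are now nonnegative multiples of 2^{1−t}. The sum of a pair never increases. A vertex with an unpaired edge had a load that was an odd multiple of 2^{-t}, hence at most 1−2^{-t}. So feasibility is preserved, and the process ends with a matching M.

Step 3 loses no weight. An edge lies in a longer piece only if the next k² edges in one of the two directions are all unmarked. This has probability at most 2e^{-k} ≤ 1/k. So round t loses at most 2^{-t}·2m/k in expectation, and E|M| ≥ E|x| − 3m/k.

Each new value depends on k^{O(1)} probes and previous values. Rounding therefore multiplies the cost by exp(O(log²k)).

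The constant vector 1/Δ is a fractional matching, so m ≤ Δν_f. With (5) we obtain E[ν − |M|] ≤ 22m/k ≤ εν/10. Markov's inequality proves the first claim of Theorem 1. The fractional claim follows from (5) in the same way. ∎

## 3. The lower bound

Set
$$K=\lfloor1/(600\varepsilon)\rfloor,\qquad d=\min(\Delta,K),\qquad \rho=10^{-4}/K^2 .$$
We may assume K is larger than any given absolute constant. Then d ≥ 3 and dK = Ω(Δ/ε). We show that estimators need exp(Ω(√(dK))) probes. The bound for LCAs follows, since converting an LCA to an estimator costs only a factor O(1/ε²).

### 3.1 The instances

Vertices have *types*, and types have *levels*:

- S has level 0;
- the core types A_i and B_i and the decoy type D_i have level i, for 1 ≤ i ≤ K;
- R and C have level K+1.

Each vertex has d ports. Its *pattern* is drawn as follows.

At a core vertex, one uniformly random port is *light* and the others are *heavy*. Independently, each port of each vertex may be *diverted* to one decoy type:

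- A port at level ℓ is diverted to D_j with probability ρ, for each 1 ≤ j < ℓ. We call these diversions *ordinary*.
- A port of A_i or B_i is diverted to D_i with probability (2K−i+1)ρ.

Thus every core port is undiverted with the same probability γ = 1−2Kρ. Assign the masses
$$m(A_i)=m(B_i)=1,\quad m(S)=\frac\gamma d,\quad m(R)=30K,\quad m(C)=\frac{\gamma}{d(1-K\rho)}\le\frac13 .$$

For j = K, …, 1, define
$$f_j(X)=m(X)\Pr[\text{a port of }X\text{ is diverted to }D_j],\qquad f_j=\sum_Xf_j(X),\qquad m(D_j)=\frac{f_j}{1-(j-1)\rho}.$$
To complete the pattern of a D_j vertex, each undiverted port independently *returns* to type X with probability f_j(X)/f_j.

Let h be the total decoy mass. Then f_j ≤ ρ(37K+h), so h ≤ 2Kρ(37K+h). It follows that
$$h\le0.01,\qquad f_j(R)/f_j\ge3/4. \tag{6}$$

The graph has two sides. Each side has m(X)N vertices of type X, and every pattern occurs in exactly its expected proportion. All these numbers are rational, so this is possible whenever N is a multiple of a suitable integer. We join the following classes of ports, on opposite sides, by independent uniform bijections.

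- Ports of X diverted to D_j are joined to ports of D_j returning to X.
- Undiverted heavy ports of A_i are joined to those of B_i.
- Undiverted light ports of A_i are joined to those of B_{i+1}, for i < K. Those of B_1 are joined to the ports of S.
- Undiverted ports of R are joined to those of R.
- In **YES**, undiverted light ports of A_K are joined to those of A_K, and undiverted ports of C to those of C.
- In **NO**, undiverted light ports of A_K are joined to undiverted ports of C.

The masses make the joined classes equal in size. Finally, split each S vertex into d leaves and merge parallel edges. The result is a bipartite graph with maximum degree at most d and at most 70KN vertices.

In YES, the undiverted light edges form a matching of size γ(2K+1)N. Adding weight 1/d for each R–R edge, counted before merging, gives a fractional matching. Hence
$$\nu\ge(1-2K\rho)(32K+1)N\ge(32K+0.99)N .$$
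In NO, the vertices of types B_i, D_i and C, together with the R vertices on one side, cover all edges. Hence
$$\nu\le2N(K+0.01+1/3)+30KN\le(32K+0.69)N .$$

For large n, choose N with n/(80K) ≤ N ≤ n/(70K), and pad with isolated vertices. The gap 0.3N exceeds 2εn. So an estimator distinguishes YES from NO with advantage at least 1/3.

### 3.2 Reduction to trees

We give the algorithm extra power. It explores the multigraph before splitting and merging, and it is told the side of each vertex and whether its type is S. Names are uniformly random within each of the four resulting groups.

An *operation* either picks an unseen vertex from a group or follows a port of a seen vertex. A probe can be simulated by d+1 operations.

Fix a bound Q on the number of operations, and let N → ∞. Each operation draws a uniform unused port or unseen vertex from a set of size Θ(N). So, up to total variation distance o(1), the algorithm explores a random forest. Roots have the same law in YES and NO. Following a port creates a new vertex, whose pattern is conditioned only on the class of its entry port. Names and entry-port numbers carry no information.

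The *state* of a non-root vertex is its type together with, for core types, whether its entry port is light or heavy. The state determines the law of the other d−1 ports. After a light entry they are all heavy. After a heavy entry a uniformly random one is light. Diversions and returns remain independent across ports. Given the states of the children, their subtrees are independent.

Label a vertex 1 if its type is S, and 0 otherwise. Let μ_x be the law of the labeling of the infinite (d−1)-ary tree whose root has state x, under the YES rules.

We also use *dummy states*, indexed by $r\in[0,\rho]^K$. A dummy has label 0. Each child independently has state D_j with probability r_j, which we count as an ordinary diversion. Otherwise the child has the same dummy state. Under the YES rules, R and C both behave as the dummy (ρ, …, ρ), and we identify them with it.

Let $\mathcal U_a$ consist of the core and decoy states of level at least a, together with all dummies that have r_j = ρ for every j < a. We will show that the states in $\mathcal U_K$ are very hard to tell apart.

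### 3.3 A notion of closeness

An *explorer* is a randomized algorithm that adaptively reads the labels of a bounded number of nodes, anywhere in the tree. Write $\mu\preceq_\alpha\mu'$ if there is a coupling of X ∼ μ and Y ∼ μ′ such that every explorer run on Y satisfies
$$\Pr[\text{it reads a node where }X\ne Y]\le\alpha\,\mathbb E[\text{number of reads}].$$
We call such a pair (X,Y) an *α-coupling*. Every coupling is a 1-coupling.

**Lemma 7.** Suppose that, conditionally on some random data, two labelings X and Y of a forest are fixed and equal outside a family of disjoint subtrees. Suppose that on those subtrees they form independent α-couplings. Then an explorer on Y reads a disagreement with probability at most α times its expected number of reads in those subtrees.

*Proof.* Condition on the data and on all subtrees but one. The explorer becomes an explorer of the remaining subtree. Apply the definition, take expectations, and sum over the subtrees. ∎

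**Lemma 8.** If $\mu\preceq_\alpha\mu''$ and $\mu'\preceq_\alpha\mu''$, then $\mu\preceq_{8\alpha}\mu'$.

*Proof.* Glue the two couplings along Y ∼ μ″ to get a triple (X, X′, Y). Call a node *discordant* if its three labels are not all equal. An explorer on Y reads a discordant node with probability at most 2α times its expected number of reads.

Take an explorer that makes q reads on X′, and cut it off after s = ⌊1/(4α)⌋ reads. Its runs on X′ and on Y coincide until a discordant node is read. So that event is the same for both runs. Its probability δ satisfies δ ≤ 2α(Eq + sδ), which gives δ ≤ 4αEq. The cutoff matters with probability at most Eq/(s+1) ≤ 4αEq. ∎

### 3.4 A block of layers is hard to cross

Set
$$\theta=\sqrt{dK\rho/6}\le\tfrac12,\qquad \sigma=2^{-12},\qquad L=\lceil2^{22}/\theta\rceil=O(\sqrt{K/d}).$$

The *b-restricted process* is the YES process in which each port is conditioned on not being diverted to any D_j with j < b. We stop it at vertices of type A_b or B_b. If it starts in $\mathcal U_b$, it stays in $\mathcal U_b$. Along any fixed ray of the tree it is a Markov chain.

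**Lemma 9.** Let b+L ≤ K and $x\in\mathcal U_{b+L}$. Let τ be an independent geometric time with mean at most 1/(σLρ). Along a fixed ray, the b-restricted process from x reaches A_b or B_b by time τ with probability at most 1/64.

*Proof.* Put s = 1/(2(d−2)) ≤ 1/2. Define a height on core states by
$$F(A_i,\text{heavy})=F(B_i,\text{light})=K-i+\tfrac12-s,$$
$$F(B_i,\text{heavy})=F(A_i,\text{light})=K-i+\tfrac12+s .$$

Consider an undiverted step. After a light entry, F does not change. After a heavy entry, F moves by 1 in one direction with probability 1/(d−1), and otherwise by 1/(d−2) in the opposite direction. The light step from A_K follows the same rule with reflection at 0.

So the new height is F′ = |F+ζ|, where Eζ = 0, |ζ| ≤ 1 and Eζ² ≤ 1/(d−2) ≤ 3/d. Using $e^t\le1+t+t^2$ for |t| ≤ 1, we get
$$\mathbb E\cosh(\theta F')\le(1+3\theta^2/d)\cosh(\theta F)=(1+K\rho/2)\cosh(\theta F). \tag{7}$$

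For b ≤ i ≤ K let ψ_i = cosh(θ(K−i))/cosh(θ(K−b)). This decreases in i and is at most $2e^{-\theta(i-b)}$. Define
$$\psi(y)=\frac{\cosh(\theta F(y))}{\cosh(\theta(K-b))}\ \text{ for core states } y,\qquad \psi(D_i)=\psi_i/2,\qquad\psi(\text{dummy})=0 .$$
A core state of level i has ψ_i ≤ ψ ≤ 2ψ_i. In particular, ψ ≥ 1 on A_b and B_b.

Conditionally on making no ordinary diversion, a step does not increase ψ in expectation:

- A core state of level i moves to D_i with probability at least Kρ, and this at least halves ψ. That offsets the growth in (7).
- By (6), D_i returns to R with probability at least 3/4. Otherwise it moves to a state with ψ ≤ 2ψ_i.
- A dummy remains a dummy.

In the restricted process each ordinary diversion has probability at most 2ρ. Together they add at most $\rho\sum_{j\ge b}\psi_j\le4\rho/\theta$ to the expectation of ψ in each step. By optional stopping, the probability in the lemma is at most
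$$\psi(x)+\frac{4\rho}{\theta}\,\mathbb E\tau\le4e^{-\theta L}+\frac4{\sigma\theta L}\le\frac1{64}. \qquad ∎$$

### 3.5 The cost doubles every 2L layers

Lemma 9 concerns a fixed ray, but an adaptive explorer may try to recognize decoys and avoid them. To handle this, we single out a small random fraction of the diversions. The explorer is unlikely to notice any of them, yet they alone are enough to block the crossing.

**Lemma 10.** Let a ≥ 1 and a+2L ≤ K. If $\mu_x\preceq_\alpha\mu_y$ for all $x,y\in\mathcal U_a$, then $\mu_x\preceq_{\alpha/2}\mu_y$ for all $x,y\in\mathcal U_{a+2L}$.

*Proof.* Let b = a+L. Let z be the dummy with r_j = ρ for j < b and r_j = 0 for j ≥ b. Obtain the dummy z⁻, with rates $r^-_j$, by reducing r_j to (1−σ)ρ for a ≤ j < b. Both dummies belong to $\mathcal U_a$.

Fix $x\in\mathcal U_{b+L}$. By Lemma 8, it suffices to prove $\mu_x\preceq_{\alpha/16}\mu_z$.

**Marks.** Independently, give each non-root node a *public mark* j with probability $r_j^-$. Also independently, *flag* it with probability
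$$\eta=\frac{\sigma L\rho}{1-\sum_jr_j^-}\ \ge\ \sigma L\rho .$$
A flagged node without a public mark receives a *secret mark*, uniform in {a, …, b−1}. In total, each mark j < b has probability exactly ρ. Given the values of all marks, each is secret with probability at most σ. A *first* marked node is a marked node with no marked proper ancestor.

Independently of all this, run the b-restricted process ξ from x on the tree.

**Three labelings.**

- To define Y, put an independent sample of $\mu_{D_j}$ on the subtree of each first marked node, where j is its mark. Label all other nodes 0. Then Y ∼ μ_z.

- To define Y⁻, change Y only on the subtrees of first marked nodes whose mark is secret. On each, use a sample of $\mu_{z^-}$ that is α-coupled to Y there. This is possible because z⁻ and D_j lie in $\mathcal U_a$.

  Conditionally on the flags and ξ, the labeling Y⁻ is the z⁻ process driven by the public marks, restarted at some nodes. Its conditional law is therefore $\mu_{z^-}$. Hence **Y⁻ is independent of the flags and ξ**.

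- Call a node u *bad* if ξ stops at u and the path from the root to u, including u, has no mark. Condition on ξ and on the marks and Y-labels outside the subtrees of bad nodes. Then Y consists of independent samples of μ_z on those subtrees. To define X, replace each of them by an α-coupled sample of $\mu_{\xi_u}$.

  Every state in $\mathcal U_b$ diverts each port to each D_j with j < b with probability ρ, independently of its other choices. So overriding ξ by the marks reproduces the unrestricted process, and X ∼ μ_x.

Call a node *exposed* if, on the path from the root to it, ξ stops before any flag occurs. Flagged nodes are marked, so every node in the subtree of a bad node is exposed. Exposure depends only on the flags and ξ. By Lemma 9, each fixed node is exposed with probability at most 1/64.

**The explorer.** Take an explorer that makes q₀ reads on Y, and cut it off after s = ⌊32/α⌋ reads. The cutoff matters with probability at most αEq₀/32. Let q and q⁻ be the numbers of reads of the truncated explorer on Y and on Y⁻, with the same coins. Let e and e⁻ count its reads of exposed nodes in these two runs.

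Let δ be the probability that the two runs differ. Given the values of the marks, Y is independent of which marks are secret. So the run on Y makes at most σEq reads, in expectation, in the subtrees where Y⁻ was changed. Lemma 7 gives δ ≤ ασEq, and therefore sδ ≤ 32σEq.

The independence of Y⁻ gives Ee⁻ ≤ Eq⁻/64. Also Eq⁻ ≤ Eq + sδ. Thus
$$\mathbb Ee\le\mathbb Ee^-+s\delta\le\frac{\mathbb Eq}{64}+2s\delta\le\Big(\frac1{64}+64\sigma\Big)\mathbb Eq=\frac{\mathbb Eq}{32}.$$

By Lemma 7 again, the truncated explorer reads a disagreement between X and Y with probability at most αEe ≤ αEq₀/32. Adding the cutoff probability gives αEq₀/16, as required. ∎

### 3.6 Proof of Theorem 2

Start with α = 1 on $\mathcal U_1$ and apply Lemma 10 repeatedly. Any two states $x,y\in\mathcal U_K$ then satisfy $\mu_x\preceq_\alpha\mu_y$ with
$$\alpha=2^{-\lfloor(K-1)/(2L)\rfloor}=\exp(-\Omega(\sqrt{dK})).$$

The YES and NO rules differ only in whether certain ports lead to state (A_K, light) or to state C. Both states lie in $\mathcal U_K$.

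Let hybrid t be the forest that uses the NO rules to create vertices of depth at most t, and the YES rules below that depth. Hybrids t−1 and t can be coupled so that they differ only on subtrees rooted at depth t, where they form independent α-couplings. By Lemma 7, an algorithm with Q operations distinguishes them with advantage at most αQ.

Hybrid 0 is the YES forest. The algorithm never passes depth Q, so it cannot distinguish hybrid Q from the NO forest. Its advantage on the finite graphs is therefore at most αQ² + o(1) as n → ∞.

With Q = ⌊1/(2√α)⌋, this advantage is less than 1/3 for all large n. An estimator must therefore make more than Q/(d+1) probes, and
$$Q/(d+1)=\exp(\Omega(\sqrt{dK}))=\exp(\Omega(\sqrt{\Delta/\varepsilon})). \qquad ∎$$
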